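\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cat}{\operatorname{CAT}(0)}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\del}{\partial_\infty}
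\newcommand{\Gl}{\Gamma_{\mathrm l}}
\newcommand{\Gr}{\Gamma_{\mathrm r}}

\title[Higher-rank solidity]{Higher-rank solidity for groups acting on $\cat$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an exact group acting properly and cocompactly on a proper $\cat$ space $X$, or more generally an exact discrete subgroup of a locally compact group acting in this way. We prove that if the von Neumann algebra $L(G)$ contains $k+1$ commuting diffuse subalgebras, $k$ of which have no amenable direct summand, then $X$ contains a flat of dimension $k+1$. This is a version of Ozawa's solidity theorem in arbitrary rank. It applies to Coxeter groups, to groups acting geometrically on buildings or cube complexes, and to all discrete subgroups of semisimple groups. As applications, every non-McDuff $\mathrm{II}_1$ subfactor of $L(G)$ is a finite tensor product of prime factors, and $L(\SL_m(\Z))$ does not embed in any amplification of $L(\SL_n(\Z))$ when $m\ge 2n$.
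\end{abstract}
\maketitle

\section{Introduction}

A finite von Neumann algebra is \textit{solid} if every diffuse subalgebra has amenable relative commutant. Ozawa \cite{Oz1} proved that $L(G)$ is solid for every hyperbolic group $G$, using the amenability of the action on the Gromov boundary. Thus the absence of flat planes in $G$ is visible in $L(G)$, although the subalgebras of $L(G)$ need not come from subgroups. Ozawa and Popa \cite{OP} extended the method to direct products of hyperbolic groups and obtained unique prime factorization theorems.

It is natural to ask what remains of this for groups acting on $\cat$ spaces, where flats are present but have bounded dimension. Boundary dynamics has already given a good deal of information about the operator algebras of these groups. Ma, Wang and Yang \cite{MWY} proved that a non-elementary $\cat$ group with a rank-one element and trivial finite radical has a topologically free strong boundary action on the visual boundary. They deduced that the boundary crossed product is purely infinite and, by \cite{Oz3}, that $C^*_r(G)$ is selfless. Higher-rank lattices and large classes of $\cat$ groups are also properly proximal \cite{BIP,HHL}, which restricts their Cartan subalgebras.

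These results do not control commuting subalgebras. As pointed out in \cite{MWY}, the action on the visual boundary need not be amenable. The hypothesis behind Ozawa's theorem, now called bi-exactness, fails for every group containing $\F_2\times\Z$, and it fails for higher-rank lattices \cite{Sak}. Its relative form \cite[Chapter 15]{BO} requires a family of subgroups that accounts for the failure, and a general $\cat$ group comes with no such family. In this paper we bound the number of commuting subalgebras directly in terms of the flats.

Throughout, $X$ is a proper $\cat$ space, and $H$ is a locally compact second countable group acting continuously, properly and cocompactly on $X$ by isometries. The group $G$ is a discrete subgroup of $H$. The basic cases are a $\cat$ group $G=H$, and a discrete subgroup of a semisimple group $H$ acting on its symmetric space or building. We write $\rk X$ for the largest dimension of a flat in $X$, which is finite.

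\subsection{Commuting subalgebras and flats}
Our main result is the following.

\begin{mainthm}\label{thmA}
Suppose that $G$ is exact. Let $p\in L(G)$ be a non-zero projection, and let $P_0,P_1,\dots,P_k\subset pL(G)p$ be pairwise commuting von Neumann subalgebras with unit $p$. Assume that $P_0$ is diffuse and that none of $P_1,\dots,P_k$ has an amenable direct summand. Then $X$ contains a flat of dimension $k+1$.
\end{mainthm}

When $\rk X=1$, this says that $L(G)$ is solid. The bound is attained whenever $G$ contains a product of $\rk X$ non-abelian free groups, and in that case $L(G)$ determines $\rk X$; see Remark \ref{rmk:sharp}. We assume nothing about rank-one elements, geodesic completeness, cell structures or weak amenability. We know of no earlier bound on $k$ for general exact $\cat$ groups, or even for $\SL_3(\Z)$.

Exactness is known for linear groups \cite{GHW}, Coxeter groups \cite{DJ}, groups acting properly on locally finite buildings \cite{Lec}, and cocompactly cubulated groups \cite{CN}. We are not aware of a non-exact $\cat$ group.

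Theorem \ref{thmA} is the special case $B=\mathbb C$ of a statement about crossed products. We write $x=\sum_g x_gu_g$ for the Fourier expansion of $x\in B\rtimes G$.

\begin{mainthm}\label{thmB}
Suppose that $G$ is exact and acts, preserving the trace, on an abelian tracial von Neumann algebra $B$. Let $M=B\rtimes G$, and let $P_0,\dots,P_k\subset pMp$ be pairwise commuting von Neumann subalgebras with unit $p\neq0$. Assume that
\begin{enumerate}[label=(\roman*)]
\item there are unitaries $v_j\in P_0$ with $\|(v_j)_g\|_2\to0$ for every $g\in G$; and
\item none of $P_1,\dots,P_k$ has an amenable direct summand.
\end{enumerate}
Then $\rk X\ge k+1$.
\end{mainthm}

Let us describe the proof. Fix a base point $o\in X$. The Fourier coefficients of a unitary define a random element $g\in G$, and hence a random segment $[o,go]$. Left and right multiplication move the two ends of this segment. By induction on $k$, we find unitaries in $P_0\vee\dots\vee P_{k-1}$ for which a typical $g$ determines a large piece of a flat $E$ of dimension at least $k$. Moving the right end does not change $E$, and moving the left end replaces $E$ by a parallel flat. Two ingredients give the inductive step.

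The first is geometric (Proposition \ref{prop:tri}). Either $E$ can be enlarged canonically, or there is a second flat $q$, parallel to $E$, which does not change when the left end moves. One may think of $E$ and $q$ as the positions of the two ends transverse to the flat.

The second is analytic (Proposition \ref{prop:escape}). Multiplication by a suitable unitary of $P_k$ makes $E$ and $q$ far apart. The direction from $E$ to $q$ is then insensitive to the right end, and it supplies one more dimension. The usual proof of bi-exactness uses one isometry into the coarse bimodule, which almost intertwines both the left and the right action. We use two maps, each of which almost intertwines one action, and show that non-amenability forces them to be almost orthogonal.

The use of local reflexivity in the analytic step comes from \cite{Oz1}, and for crossed products from \cite{Oz2}. The geometric step is modelled on the theorem of Adams and Ballmann \cite{AB}, its measured version \cite{AH}, and the treatment of amenable normal subgroups in \cite{CM}. Inequality \eqref{eq:pi} is a variant of $\pi$-convergence \cite{PS}, and the iteration resembles Caprace's refined boundary \cite{Cap}.

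\subsection{Applications}
The first application is the existence of prime factorizations.

\begin{cor}\label{cor:prime}
Let $G$ be exact. Every $\mathrm{II}_1$ subfactor of $L(G)$ which is not McDuff is a tensor product of at most $\rk X$ prime factors.
\end{cor}

This applies to $L(G)$ itself for the exact groups among those of \cite{MWY} mentioned above, since they are acylindrically hyperbolic with trivial finite radical and so are not inner amenable \cite{DGO}. The second application is an obstruction to embeddings, with no restriction on the index or on the relative commutant.

\begin{cor}\label{cor:embed}
Let $G$ be exact, let $n=\rk X$, and let $d\ge1$.
\begin{enumerate}[label=(\roman*)]
\item If a group $\Lambda$ contains $\F_2^{\,n+1}$, then there is no non-zero $*$-homomorphism $C^*_r(\Lambda)\to M_d(L(G))$. In particular, $C^*_r(\Lambda)$ does not embed in $M_d(C^*_r(G))$, and $L(\Lambda)$ does not embed in $M_d(L(G))$.
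\item Let $G\curvearrowright\Omega$ be a free probability measure preserving action. No subset of positive measure carries a free action of $\F_2^{\,n}\times\Z$ whose orbits are contained in $G$-orbits.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:examples}
The number of pairwise commuting non-amenable subfactors of $L(G)$ is at most
\begin{enumerate}[label=(\roman*)]
\item the real rank of $H$, if $G$ is a discrete subgroup of a connected semisimple linear Lie group $H$;
\item the largest rank of a free abelian subgroup of $W$, if $G$ acts geometrically on a locally finite building of type $(W,S)$, for instance if $G=W$;
\item $\dim X$, if $G$ acts geometrically on a $\cat$ cube complex $X$.
\end{enumerate}
Moreover, if $m\ge2n$, then $L(\SL_m(\Z))$ does not embed in $M_d(L(\SL_n(\Z)))$ for any $d$.
\end{cor}

We do not prove that the factors of irreducible higher-rank lattices are prime, and we do not claim that the bound in (i) is optimal for simple Lie groups.

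\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the facts we need about $\cat$ spaces and exact groups. Sections \ref{sec:geom} and \ref{sec:limit} contain the geometric and the analytic ingredient, respectively. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{$\cat$ geometry}
Our general reference is \cite{BH}. Fix $r_0$ such that the $H$-translates of $K=\bar B(o,r_0)$ cover $X$. By cocompactness, if $X$ contains $k$-dimensional Euclidean balls of arbitrarily large radius, then $\rk X\ge k$.

In this subsection, $Y$ is a closed convex subset of $X$. For $y\in Y$, $q\in Y\cup\del Y$ and $0\le r\le d(y,q)$, let $\psi^q_r(y)$ be the point at distance $r$ from $y$ on the geodesic from $y$ to $q$.

\begin{lem}\label{lem:slide}
Whenever the terms are defined, $d(\psi^q_r(y),\psi^q_r(y'))\le d(y,y')$. If $q,q'\in Y$, then also
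\[
d(\psi^q_r(y),\psi^{q'}_r(y))\le \frac{2r\,d(q,q')}{d(y,q)}.
\]
\end{lem}
\begin{proof}
For $q,q'\in Y$, both inequalities hold in the Euclidean plane, and so they hold in $Y$ by comparison. The case $q\in\del Y$ follows by taking a limit.
\end{proof}

Two flats are \textit{parallel} if their Hausdorff distance $d_H$ is finite. The union of the flats parallel to a flat $E$ is closed and convex, and it splits as $E\times Y_E$ \cite[II.2.12--15]{BH}. We regard the points of the proper $\cat$ space $Y_E$ as the flats parallel to $E$. Its boundary is a closed subset of $\del X$. A point $a$ belongs to $\del Y_E$ exactly when $E$ bounds a flat half-space $E\times[0,\infty)$ whose orthogonal rays end at $a$. In that case the Busemann function of $a$ is constant on each flat parallel to $E$.

Let $b_a$ be the Busemann function of $a\in\del X$ with $b_a(o)=0$. Its asymptotic slope along a ray to $\eta$ is $-\cos\angle(a,\eta)$, where $\angle$ is the angular metric \cite[Lemma 3.1]{KLM}. For $\beta,\beta'\in\Prob(\del X)$, put
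\[
f_\beta=\int b_a\,d\beta(a),\qquad \sigma_\beta(\eta)=-\int\cos\angle(a,\eta)\,d\beta(a),\qquad I(\beta,\beta')=-\int\sigma_\beta\,d\beta'.
\]
The function $f_\beta$ is convex, and $f_\beta(x)$ is continuous in $(\beta,x)$. The number $\sigma_\beta(\eta)$ is the asymptotic slope of $f_\beta$ at $\eta$. It is a supremum of difference quotients, so it is lower semicontinuous in $(\beta,\eta)$. The form $I$ is symmetric.

The space $(\del Y,\angle)$ is a complete $\operatorname{CAT}(1)$ space, and it is finite-dimensional by \cite[Theorem C]{Kle}. We therefore have the following fact.

\begin{lem}[\cite{BL,FNS}]\label{lem:centre}
A non-empty subset of $\del Y$ of angular diameter at most $\pi/2$ has radius less than $\pi/2$. Hence it has a unique circumcentre, which lies in its closed convex hull.
\end{lem}

The next two lemmas extract a boundary point or a flat from a measure. The first is a standard argument; compare \cite[Proposition 3.2]{CM}.

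\begin{lem}\label{lem:nomin}
Let $\beta\in\Prob(\del Y)$, and suppose that $f_\beta$ has no minimum on $Y$. Then there is a canonical point $\xi\in\del Y$ such that $\angle(\xi,\eta)\le\pi/2$ for every $\eta\in\del Y$ with $\sigma_\beta(\eta)\le0$.
\end{lem}
\begin{proof}
Let $N=\{\eta\in\del Y:\sigma_\beta(\eta)\le0\}$, and let $N'$ be the set of points of $N$ within angle $\pi/2$ of every point of $N$. Then $N'$ is closed and convex, and it has diameter at most $\pi/2$. We take $\xi$ to be its circumcentre, so it remains to show that $N'\ne\emptyset$.

Fix $y\in Y$. Let $y_i$ be its projection to the sublevel set $\{f_\beta\le c_i\}$ in $Y$, where $c_i\downarrow\inf_Y f_\beta$. A subsequence of $(y_i)$ converges to a point $\eta_0\in\del Y$, and $\eta_0\in N$ because $f_\beta\le f_\beta(y)$ on $[y,y_i]$. Let $\eta\in N$. The ray from $y_i$ to $\eta$ stays in the sublevel set, so $\angle_{y_i}(y,\eta)\ge\pi/2$. By the first variation formula and convexity, $b_\eta$ is non-increasing along the segment from $y$ to $y_i$. Hence it is non-increasing along the ray from $y$ to $\eta_0$, which gives $\angle(\eta,\eta_0)\le\pi/2$. Thus $\eta_0\in N'$.
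\end{proof}

\begin{lem}\label{lem:min}
Let $\beta\in\Prob(\del Y)$. Suppose that $f_\beta$ has a minimum on $Y$ and that $I(\beta,\beta)\ge0$. Then for some $y\in Y$, the closed convex hull of the rays from $y$ to $\supp\beta$ is a flat of positive dimension. Any two flats of this form are parallel.
\end{lem}
\begin{proof}
Let $C\subset Y$ be the minimum set. We have $\sigma_\beta\ge0$ on $\del Y$ and $\int\sigma_\beta\,d\beta\le0$. So $\sigma_\beta=0$ $\beta$-almost everywhere, which gives $I(\beta,\beta)=0$ and $\supp\beta\subset\del C$. Since $f_\beta$ is constant on $C$, almost every $b_a$ is affine on $C$. By continuity this holds for all $a\in\supp\beta$.

By \cite[Theorem 1.6]{AB}, there is an isometric embedding of $C$ in the product of a $\cat$ space and a Hilbert space, such that every point of $\del C$ with affine Busemann function lies in the boundary of the Hilbert factor. Let $e_a$ be the unit vector corresponding to $a\in\supp\beta$. For $y\in C$, the convex hull of the rays from $y$ to $\supp\beta$ is a copy of the convex cone generated by the $e_a$. Its span has dimension at most $\rk X$. Moreover,
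\[
\Big\|\int e_a\,d\beta(a)\Big\|^2=I(\beta,\beta)=0.
\]
Hence a linear functional which is non-negative on all the $e_a$ vanishes on all of them. The cone therefore equals its span, and it is a flat.

Let $F,F'$ be two flats as in the statement. The convex function $d(\cdot,F')$ on $F$ is non-increasing in each direction of $\supp\beta$. These directions span $F$ positively, so the function is constant. By symmetry, $F$ and $F'$ are parallel.
\end{proof}

\subsection{Measurable fields}
Let a countable group $\Gamma$ act on a standard probability space $(Z,m)$, preserving the measure class, and let $\alpha:\Gamma\times Z\to H$ be a Borel cocycle. A \textit{field} is a Borel assignment $z\mapsto F(z)$ of objects on which $H$ acts, such as points, closed sets or measures. We write
\[
F_\gamma(z)=\alpha(\gamma,z)^{-1}F(\gamma z).
\]
The field is \textit{invariant} under a subgroup if $F_\gamma=F$ almost everywhere for each $\gamma$ in that subgroup.

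Borel sets with $\sigma$-compact sections have Borel projections and Borel selections \cite[Theorem 18.18]{Kec}. Since angles and slopes are lower semicontinuous, it follows that the minimum sets, circumcentres and parallel sets considered above depend in a Borel way on their data.

Suppose that the action of a subgroup $\Lambda$ on $Z$ is amenable in the sense of Zimmer \cite{Zim}. Then every $\Lambda$-invariant field of non-empty closed subsets of a compact metrizable $H$-space supports a $\Lambda$-invariant field of probability measures. The action is amenable, for every quasi-invariant measure, if $Z$ maps $\Lambda$-equivariantly to a topologically amenable compact $\Lambda$-space.

\subsection{Exactness and non-amenable subalgebras}
From now on $G$ is exact, and $M=B\rtimes G$ and $p$ are as in Theorem \ref{thmB}. Let $\tau$ be the trace of $M$. Let $A_0$ be the algebra of finite sums $\sum x_gu_g$, and let $A$ be its norm closure. The group $G$ has a topologically amenable action on a compact metrizable space $\Theta$. The $C^*$-algebra $A$ is exact, and hence locally reflexive. See \cite[Chapters 5, 9 and 10]{BO} for these facts.

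\begin{lem}\label{lem:gap}
Let $P\subset pMp$ have no amenable direct summand, and let $\delta>0$. There are unitaries $y_1,\dots,y_n\in P$ and elements $c_1,\dots,c_n\in A_0$ such that
\[
\|c_i-y_i\|_2<\delta\|p\|_2\qquad\text{and}\qquad \Big\|\frac1n\sum_i c_i\otimes\bar c_i\Big\|_{A\otimes_{\min}\bar A}<\delta.
\]
\end{lem}
\begin{proof}
By \cite[Lemma 2.2]{Haa}, every non-zero central projection of $P$ dominates a non-zero central projection $f$ with the following property: there is a finite tuple of unitaries $x$ of $Pf$ for which the average of $x\otimes\bar x$ has norm less than $1$. By passing to products, we make this norm less than $\delta$. We may also assume that the tuple is invariant under $x\mapsto-x$.

Choose finitely many orthogonal projections $f_l$ of this kind with $\|p-\sum f_l\|_2<\delta\|p\|_2$. Let $x_1,\dots,x_n$ be all the sums formed by taking one member from each tuple. The cross terms cancel because of the signs, so $\|\frac1n\sum x_i\otimes\bar x_i\|_{\min}<\delta$. Put $y_i=x_i+p-\sum f_l$.

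By local reflexivity, there are contractive completely positive maps from the operator system spanned by the $x_i$ into $A$ which converge to the inclusion point-ultraweakly in $M$. After taking convex combinations, they converge pointwise in $\|\cdot\|_2$. These maps do not increase the minimal tensor norm. We take $c_i\in A_0$ close in norm to the image of $x_i$ under a suitable one of them.
\end{proof}

Equip $H$ with a left Haar measure, and let $H$ act on $L^2(H)$ by left translation. We make $\mathcal K=L^2(H)\otimes L^2(M)$ into an $A_0$-bimodule by
\[
(bu_s)\cdot(w\otimes\xi)\cdot x=sw\otimes bu_s\xi x .
\]

\begin{lem}\label{lem:coarse}
For $c_i\in A_0$ and $\eta,\eta'\in\mathcal K$, we have
$\big|\sum_i\langle c_i\eta,\eta'c_i\rangle\big|\le\big\|\sum_i c_i\otimes\bar c_i\big\|_{\min}\|\eta\|\|\eta'\|$.
\end{lem}
\begin{proof}
Let $H_0$ be a Borel fundamental domain for the left action of $G$ on $H$. Then $\mathcal K$ is the orthogonal sum of the subspaces $L^2(xH_0)\otimes L^2(B)u_g$, with $x,g\in G$. These are invariant under both actions of $B$, and $G\times G$ permutes them freely and transitively. Since $B$ is abelian, the two actions of $B$ give a representation of $B\otimes_{\min}\bar B$. So $\mathcal K$ carries a regular representation of the reduced crossed product $(B\otimes_{\min}\bar B)\rtimes_r(G\times G)=A\otimes_{\min}\bar A$, in which $c\otimes\bar c$ acts by $\eta\mapsto c\eta c^*$.
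\end{proof}

\section{Commuting actions on parallel sets}\label{sec:geom}

In this section, $\Gamma=\Gl\times\Gr$ is a product of countable groups acting on $(Z,m)$ with a cocycle $\alpha$ as above, and the action of $\Gl$ is amenable. Let $E(z)$ be a field of flats with base points $b(z)\in E(z)$, such that $E_\gamma(z)$ is parallel to $E(z)$ for all $\gamma\in\Gamma$. The field $Y(z)=Y_{E(z)}$ is then $\Gamma$-invariant. Since the two factors commute, if a field $F$ is $\Gl$-invariant, then so is $F_\gamma$ for every $\gamma\in\Gamma$.

\begin{prop}\label{prop:tri}
Up to a null set, $Z$ is a disjoint union of three $\Gamma$-invariant Borel sets $Z_a$, $Z_b$ and $Z_c$, which carry, respectively,
\begin{enumerate}[label=(\alph*)]
\item a $\Gl$-invariant field of points $q(z)\in Y(z)$;
\item a $\Gamma$-invariant field of points $\eta(z)\in\del Y(z)$;
\item a $\Gamma$-invariant field of parallel classes of flats of positive dimension in $Y(z)$.
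\end{enumerate}
\end{prop}

The point is that the objects in (b) and (c) are invariant under the whole group, whose action need not be amenable. We first construct a measure which pairs non-negatively with every invariant measure.

\begin{lem}\label{lem:acute}
Suppose that no $\Gl$-invariant set of positive measure carries a $\Gl$-invariant field of points of $Y(z)$. Then there is a $\Gl$-invariant field $\beta(z)\in\Prob(\del Y(z))$, with $\Gamma$-invariant support, such that
\begin{equation}\label{eq:acute}
I(\beta(z),\beta'(z))\ge0\quad\text{almost everywhere}
\end{equation}
for every $\Gl$-invariant field $\beta'(z)\in\Prob(\del Y(z))$.
\end{lem}
\begin{proof}
Let $\mathcal F$ be a countable, possibly empty, family of $\Gl$-invariant fields of probability measures on $\del Y(z)$. Let $J_{\mathcal F}(z)$ be the set of pairs $(a^+,a^-)\in\del Y(z)\times\del Y(z)$ such that
\begin{equation}\label{eq:pi}
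\sigma_{\beta'(z)}(a^+)+\sigma_{\beta'(z)}(a^-)\le0\qquad\text{for all }\beta'\in\mathcal F.
\end{equation}
This is a $\Gl$-invariant field of compact sets.

\textbf{Step 1.} \textit{The set $J_{\mathcal F}(z)$ is non-empty for almost every $z$.} Put
\[
\pi(z)=\big(E(z),b(z),(\beta'(z))_{\beta'\in\mathcal F}\big),
\]
where closed sets carry the Chabauty topology and measures carry the weak-$*$ topology. The target of $\pi$ has a countable base. For a basic open set $U$, the set
\[
\{E_\gamma(z):\gamma\in\Gl,\ \pi(\gamma z)\in U\}\subset Y(z)
\]
is a $\Gl$-invariant field. Where it is non-empty and bounded, its circumcentre is a $\Gl$-invariant field of points. By hypothesis this happens only on a null set. So for almost every $z$ there are $\gamma_i\in\Gl$ with
\[
\pi(\gamma_iz)\to\pi(z)\qquad\text{and}\qquad l_i:=d_H(E(z),E_{\gamma_i}(z))\to\infty.
\]

Let $\ell_i^+$ be the shortest segment from $b(z)$ to $E_{\gamma_i}(z)$. Let $\ell_i^-$ be the shortest segment from $b(\gamma_iz)$ to $\alpha(\gamma_i,z)E(z)$. The segments $\ell_i^+$ and $\alpha(\gamma_i,z)^{-1}\ell_i^-$ project to the same segment of $Y(z)$, of length $l_i$, with opposite orientations.

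Let $\beta'\in\mathcal F$. By invariance, the increment of $f_{\beta'(z)}$ along $\ell_i^+$ and the increment of $f_{\beta'(\gamma_iz)}$ along $\ell_i^-$ add up to zero. By convexity, for $0\le T\le l_i$ we obtain
\[
\big[f_{\beta'(z)}(\ell_i^+(T))-f_{\beta'(z)}(\ell_i^+(0))\big]+\big[f_{\beta'(\gamma_iz)}(\ell_i^-(T))-f_{\beta'(\gamma_iz)}(\ell_i^-(0))\big]\le0.
\]
Pass to a subsequence along which $\ell_i^\pm$ converge to rays from $b(z)$, with endpoints $a^\pm$. The flat strips $E(z)\times\ell_i^+$ and $E(\gamma_iz)\times\ell_i^-$ converge to flat half-spaces bounded by $E(z)$. Hence $a^\pm\in\del Y(z)$. In the last inequality, let $i\to\infty$, divide by $T$, and let $T\to\infty$. This gives \eqref{eq:pi}.

\textbf{Step 2.} Fix a compatible metric on $\del X\times\del X$ and a dense sequence $(x_i)$ in it. The quantity
\[
\int\sum_i2^{-i}\dist(x_i,J_{\mathcal F}(z))\,dm(z)
\]
is bounded and increases with $\mathcal F$. A countable union of countable families is countable, so the supremum is attained by some $\mathcal F$. Adding one more field to this family changes $J_{\mathcal F}$ only on a null set. Thus, for every $\Gl$-invariant field $\beta'$, the inequality in \eqref{eq:pi} holds on $J_{\mathcal F}(z)$ for almost every $z$.

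By amenability, $J_{\mathcal F}$ supports a $\Gl$-invariant field of probability measures. Let $\beta^0$ be the average of its two marginals. Integrating \eqref{eq:pi} shows that $\beta^0$ satisfies \eqref{eq:acute} for every $\beta'$. This property passes to the translates $\beta^0_\gamma$, $\gamma\in\Gr$, and to their convex combinations. Let $\beta$ be a convex combination of all these translates with positive coefficients. Its support is $\Gamma$-invariant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
The $\Gl$-invariant sets that carry a $\Gl$-invariant field of points of $Y(z)$ are closed under countable unions. So there is a largest one, $Z_a$, up to null sets. It is $\Gr$-invariant by maximality. On its complement, let $\beta$ be given by Lemma \ref{lem:acute}.

Let $Z^*$ be the set of $z\notin Z_a$ such that $f_{\beta(z)}$ has no minimum on $Y(z)$. This set is $\Gl$-invariant, and Lemma \ref{lem:nomin} gives a $\Gl$-invariant field $\xi(z)\in\del Y(z)$ on it. For $\gamma\in\Gr$, apply \eqref{eq:acute} to the field that equals the Dirac mass at $\xi_\gamma(z)$ on $\gamma^{-1}Z^*$ and equals $\beta$ elsewhere. We get $\sigma_{\beta(z)}(\xi_\gamma(z))\le0$. By Lemma \ref{lem:nomin}, $\angle(\xi(z),\xi_\gamma(z))\le\pi/2$ wherever both points are defined.

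Translating this inequality by $\Gr$, we see that for almost every $z\in Z_b:=\Gr Z^*$ the set
\[
\{\xi_\gamma(z):\gamma\in\Gr,\ \gamma z\in Z^*\}
\]
is non-empty and has diameter at most $\pi/2$. These sets form a $\Gamma$-invariant field. Their circumcentres, given by Lemma \ref{lem:centre}, prove (b).

On the remaining set $Z_c$, the function $f_{\beta(z)}$ has a minimum on $Y(z)$, and $I(\beta(z),\beta(z))\ge0$. Lemma \ref{lem:min} gives a parallel class of flats which depends only on $\supp\beta(z)$. It is therefore $\Gamma$-invariant.
\end{proof}

\section{Limits of Fourier distributions}\label{sec:limit}

\subsection{Subalgebras that see flats}
From now on $\Gamma=G\times G$, with $\Gl=G\times\{e\}$ and $\Gr=\{e\}\times G$. An element $\gamma=(s,t)$ acts on $G$ by $\gamma g=sgt^{-1}$, and we put $o_\gamma=s^{-1}o$. A unitary $v\in pMp$ defines a probability measure on $G$ by
\[
\mu_v(g)=\|v_g\|_2^2/\tau(p).
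\]

Let $\B^k_T$ be the set of isometrically embedded closed Euclidean balls in $X$ of radius $T$ and of dimension at least $k$. For two such balls, let $\dist$ be the maximum of their Hausdorff distance and the distance between their centres. This is a separable $H$-invariant metric. For a map $D:G\to\B^k_T$ and $\gamma=(s,t)$, put $D^\gamma(g)=s^{-1}D(\gamma g)$.

\begin{defn}\label{defn:sees}
A von Neumann subalgebra $Q\subset pMp$ \textit{sees $k$-flats} if the following holds. For every finite $\Sigma\subset\Gamma$ and every $T\ge1$, there are $v\in\U(Q)$ and $D:G\to\B^k_T$ such that the set of $g\in G$ satisfying
\begin{equation}\label{eq:sees}
\dist\big(D^\gamma(g),D^{\gamma'}(g)\big)<d(o_\gamma,o_{\gamma'})+1/T\qquad\text{for all }\gamma,\gamma'\in\Sigma
\end{equation}
has $\mu_v$-measure greater than $1-1/T$.
\end{defn}

If some subalgebra sees $k$-flats, then $\rk X\ge k$. The right side of \eqref{eq:sees} does not involve the second coordinates of $\gamma$ and $\gamma'$. So the ball is almost unchanged by right multiplication.

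\begin{lem}\label{lem:base}
An algebra $P_0$ as in Theorem \ref{thmB}(i) sees $1$-flats.
\end{lem}
\begin{proof}
Let $D(g)$ be the initial segment of $[o,go]$ of length $2T$, chosen arbitrarily for the finitely many $g$ with $d(o,go)<2T$. For $\gamma=(s,t)\in\Sigma$ and $g$ outside a finite set,
\[
D^\gamma(g)=\{\psi_r^{gt^{-1}o}(o_\gamma):0\le r\le2T\}.
\]
The distances between the points $gt^{-1}o$ do not depend on $g$. So Lemma \ref{lem:slide} gives \eqref{eq:sees} for all $g$ outside a finite set, and the $\mu_{v_j}$-measure of that set tends to zero.
\end{proof}

\subsection{The limit system}\label{sec:system}
Suppose that $Q$ sees $k$-flats. Choose finite sets $\Sigma_j$ which contain the identity and increase to $\Gamma$. Let $v_j$ and $D_j$ be given by Definition \ref{defn:sees} for $\Sigma=\Sigma_j$ and $T=j$. For each $g$, choose $h_j(g)\in H$ such that the centre of $h_j(g)^{-1}D_j(g)$ lies in $K$. Then
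\[
\alpha_j(\gamma,g)=h_j(\gamma g)^{-1}s\,h_j(g),\qquad\gamma=(s,t),
\]
is a cocycle for the action of $\Gamma$ on $G$.

Let $\mathcal C$ be the compact metrizable space of pairs $(E,b)$, where $E\subset X$ is closed and $b\in E\cap K$, with the Chabauty topology. We mark each ball by its centre. Let $H^+=H\cup\{\infty\}$ be the one-point compactification, and fix $\theta_0\in\Theta$. Consider the compact metrizable space
\[
Z=\big(\mathcal C\times\Theta\times(H^+)^\Gamma\big)^\Gamma,\qquad(\gamma'z)_\gamma=z_{\gamma\gamma'}.
\]
We denote the coordinate of $z$ at the identity by $\big((E(z),b(z)),\theta(z),\alpha(\cdot,z)\big)$. There is a unique $\Gamma$-equivariant map $\iota_j:G\to Z$ such that this coordinate of $\iota_j(g)$ is
\[
\big(h_j(g)^{-1}D_j(g),\ g\theta_0,\ \alpha_j(\cdot,g)\big).
\]

Fix a free ultrafilter $\omega$ on $\mathbb N$. For $u\in\U(pMp)$, put
\[
\nu_u=\lim_{j\to\omega}(\iota_j)_*\mu_{uv_j}\in\Prob(Z),
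\]
and put $\nu=\nu_p$. Let $m$ be a convex combination of all the translates $\gamma\nu$ with positive coefficients. This measure is quasi-invariant.

\begin{lem}\label{lem:system}
On an $m$-conull invariant set, $\alpha$ is a cocycle with values in $H$, each $E(z)$ is a flat of dimension at least $k$, and
\begin{equation}\label{eq:lip}
\max\big\{d(b_\gamma(z),b_{\gamma'}(z)),\ d_H(E_\gamma(z),E_{\gamma'}(z))\big\}\le d(o_\gamma,o_{\gamma'})\qquad(\gamma,\gamma'\in\Gamma).
\end{equation}
The action of $\Gl$ on $(Z,m)$ is amenable.
\end{lem}
\begin{proof}
The measure $\nu$ is concentrated on the limits of sequences $\iota_{j_i}(g_i)$, where $j_i\to\infty$ and $g_i$ satisfies \eqref{eq:sees} for $D_{j_i}$, $\Sigma_{j_i}$ and $T=j_i$.

At a point $z=\iota_j(g)$ we have $E_\gamma(z)=h_j(g)^{-1}D_j^\gamma(g)$. So if $g$ satisfies \eqref{eq:sees}, then \eqref{eq:lip} holds on $\Sigma_j$ up to an error $1/j$. In particular, for $\gamma\in\Sigma_j$, the element $\alpha_j(\gamma,g)^{-1}$ sends a point of $K$ to within $d(o,o_\gamma)+1$ of $K$. By properness it lies in a compact subset of $H$ that depends only on $\gamma$.

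Hence, at a limit point, all values of $\alpha$ lie in $H$, and the cocycle identity and \eqref{eq:lip} hold. A limit of Euclidean balls with centres in $K$ and radii tending to infinity is a flat, here of dimension at least $k$. By the cocycle identity, the same properties hold at all translates of the limit point. Finally, $\theta((s,e)z)=s\theta(z)$ on the image of every $\iota_j$, and hence almost everywhere. This gives amenability.
\end{proof}

Thus we are in the setting of Section \ref{sec:geom}. In addition, the field $(E,b)$ is $\Gr$-invariant by \eqref{eq:lip}.

\begin{lem}\label{lem:nuu}
Each $\nu_u$ is absolutely continuous with respect to $m$, and $\nu_u(W)=\nu(W)$ for every $\Gl$-invariant Borel set $W$.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the Hilbert space ultrapower of $L^2(M)$ along $\omega$, and let $\zeta=(v_j/\|p\|_2)_j\in\mathcal H$. For $x\in M$, both $\|x\zeta\|$ and $\|\zeta x\|$ are at most $\|x\|_2/\|p\|_2$. Let $f\in C(Z)$ act on $\mathcal H$ by multiplying the $g$-th Fourier coefficient of the $j$-th term by $f(\iota_jg)$. Denote the spectral projections of this representation by $1_W$. They commute with $B$ and satisfy $u_s1_Wu_s^*=1_{(s,e)W}$. Moreover, $\nu_u(W)=\|1_Wu\zeta\|^2$.

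Choose contractions $x_i\in A_0$ with $\|x_i-u\|_2\to0$. If $m(W)=0$, then $1_Wx_i\zeta=0$ for all $i$, so $\nu_u(W)=0$. If $W$ is $\Gl$-invariant, then $1_W$ commutes with $A_0$, and so $\nu_u(W)=\lim_i\langle1_Wx_i^*x_i\zeta,\zeta\rangle=\nu(W)$.
\end{proof}

A \textit{step map} on $Z$ is a map with finitely many values whose level sets are Borel and have $m$-null boundary. Every Borel map from $Z$ to a separable metric space is a limit in $m$-measure of step maps. The convergence then also holds in measure for each $\nu_u$ and for each translate of $\nu_u$.

\subsection{Separating the left and right actions}

For a field $w$ of vectors in the unit ball of $L^2(H)$, put
\[
\df_\gamma(w)=\Big(\int\|w_\gamma(z)-w(z)\|^2\,d\nu(z)\Big)^{1/2}.
\]

\begin{prop}\label{prop:escape}
Let $P\subset pMp$ commute with $Q$ and have no amenable direct summand. Let $W\subset Z$ be Borel, and let $\kappa>0$. Suppose that $w_N$ and $w'_N$ are fields of non-negative functions in the unit ball of $L^2(H)$ such that
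\begin{enumerate}[label=(\roman*)]
\item $\df_\gamma(w_N)\to0$ for $\gamma\in\Gl$, and $\df_\gamma(w_N')\to0$ for $\gamma\in\Gr$;
\item $\langle w_N(z),w'_N(z)\rangle\ge\kappa$ for all $z\in W$ and all $N$.
\end{enumerate}
Then $\inf_{u\in\U(P)}\nu_u(W)=0$.
\end{prop}
\begin{proof}
Fix $0<\delta<1$, and take $y_i$ and $c_i$ from Lemma \ref{lem:gap}. Let $S\subset G$ be a finite symmetric set containing the supports of the $c_i$. We claim that there is a constant $C$, depending only on the $c_i$, such that all fields $w,w'$ in the unit ball satisfy
\begin{equation}\label{eq:main}
\Big|\frac1n\sum_i\int\langle w,w'\rangle\,d\nu_{y_i}\Big|\le4\delta+C\sum_{s\in S}\big(\df_{(s,e)}(w)+\df_{(e,s)}(w')\big).
\end{equation}
Applying this to $w_N,w'_N$ and letting $N\to\infty$ gives $\nu_{y_i}(W)\le4\delta/\kappa$ for some $i$. This proves the proposition.

It suffices to prove \eqref{eq:main} for step maps. Define contractions $V_j:L^2(M)\to\mathcal K$ by
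\[
V_j\Big(\sum_g\xi_gu_g\Big)=\sum_g h_j(g)w(\iota_jg)\otimes\xi_gu_g.
\]
Let $V$ be their ultraproduct, and define $V'$ from $w'$ in the same way. Both maps commute with the left and right actions of $B$. With $\zeta$ as in the proof of Lemma \ref{lem:nuu}, we have
\begin{equation}\label{eq:overlap}
\langle Vu\zeta,V'u\zeta\rangle=\int\langle w,w'\rangle\,d\nu_u\qquad(u\in\U(pMp)).
\end{equation}

For $\gamma=(s,t)$ and $z=\iota_jg$, the definition of $\alpha_j$ gives
\[
\|s\,h_j(g)w(z)-h_j(\gamma g)w(\gamma z)\|=\|w(z)-w_\gamma(z)\|.
\]
As a function of $z$, the right side is bounded, and it is continuous at $\nu$-almost every point. Therefore
\begin{equation}\label{eq:defect}
\|V(u_s\zeta)-u_sV\zeta\|=\df_{(s,e)}(w),\qquad\|V'(\zeta u_s)-(V'\zeta)u_s\|=\df_{(e,s^{-1})}(w').
\end{equation}

Since $P$ commutes with $Q$, we have $y_i\zeta=\zeta y_i$. Both $c_i\zeta$ and $\zeta c_i$ are within $\delta$ of this unit vector. So $\langle Vy_i\zeta,V'y_i\zeta\rangle$ is within $3\delta$ of $\langle V(c_i\zeta),V'(\zeta c_i)\rangle$. By \eqref{eq:defect}, the latter differs from $\langle c_iV\zeta,(V'\zeta)c_i\rangle$ by at most the last term of \eqref{eq:main}, for a suitable $C$. Finally, Lemma \ref{lem:coarse} gives
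\[
\Big|\frac1n\sum_i\langle c_iV\zeta,(V'\zeta)c_i\rangle\Big|\le\delta.
\]
Together with \eqref{eq:overlap}, this proves \eqref{eq:main}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{prop}\label{prop:step}
Suppose that $Q\subset pMp$ sees $k$-flats, and that $P\subset pMp$ commutes with $Q$ and has no amenable direct summand. Then $P\vee Q$ sees $(k+1)$-flats.
\end{prop}
\begin{proof}
Form the limit system of \S\ref{sec:system}, and decompose $Z=Z_a\sqcup Z_b\sqcup Z_c$ as in Proposition \ref{prop:tri}. Recall that on $Z_a$, the point $q(z)\in Y(z)$ is a flat parallel to $E(z)$.

\textbf{Step 1.} \textit{For every $R>0$, the set $W_R=\{z\in Z_a:d_H(E(z),q(z))\le R\}$ satisfies $\inf_{u\in\U(P)}\nu_u(W_R)=0$.}

For $x\in X$, put $U(x,r)=\{h\in H:d(ho,x)\le r\}$, and denote Haar measure by $|\cdot|$. Let $r_1=r_0+1$ and $r_2=r_1+R$. By properness and cocompactness, there are constants $k_1,k_2$ with
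\[
0<k_1\le|U(x,r_1)|\le|U(x,r_2)|\le k_2<\infty\qquad\text{for all }x\in X.
\]
For a flat $F$ and a point $x_0\in F$, let $\varrho_N(F,x_0)\in L^1(H)$ be the average of the probability densities $1_{U(x,r_2)}/|U(x,r_2)|$, as $x$ ranges over the ball of radius $N$ about $x_0$ in $F$ with normalized Lebesgue measure. This construction is $H$-equivariant. Let $\bar b(z)$ be the projection of $b(z)$ to $q(z)$, and put
\[
w_N(z)=1_{Z_a}(z)\,\varrho_N(q(z),\bar b(z))^{1/2},\qquad w_N'(z)=\varrho_N(E(z),b(z))^{1/2}.
\]

The field $w'_N$ is $\Gr$-invariant. For $\gamma\in\Gl$, the function $(w_N)_\gamma(z)$ is formed from the same flat $q(z)$ as $w_N(z)$, with the centre moved by at most $d(o,o_\gamma)$. Euclidean balls form a F\o lner sequence, and $\|\varrho^{1/2}-\varrho'^{1/2}\|_2^2\le\|\varrho-\varrho'\|_1$ for any two densities. So $\df_\gamma(w_N)\to0$.

Let $z\in W_R$. Projection maps the ball of radius $N$ about $b(z)$ in $E(z)$ isometrically onto the ball of radius $N$ about $\bar b(z)$ in $q(z)$. If it sends $x$ to $\bar x$, then $U(x,r_1)\subset U(x,r_2)\cap U(\bar x,r_2)$. So both densities dominate the average of the functions $1_{U(x,r_1)}/k_2$. It follows that $\langle w_N(z),w'_N(z)\rangle\ge k_1/k_2$. Step 1 now follows from Proposition \ref{prop:escape}.

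\textbf{Step 2.} \textit{Let $\Sigma\subset\Gamma$ be a finite set containing the identity, and let $T\ge1$. There are $u\in\U(P)$ and a field $\Delta(z)\in\B^{k+1}_T$ such that}
\begin{equation}\label{eq:new}
\dist\big(\Delta_\gamma(z),\Delta_{\gamma'}(z)\big)<d(o_\gamma,o_{\gamma'})+1/T\qquad(\gamma,\gamma'\in\Sigma)
\end{equation}
\textit{on a set of $\nu_u$-measure greater than $1-1/T$.}

In the splitting $E(z)\times Y(z)$, write $b(z)=(x_0,y)$ and $b_\gamma(z)=(x_\gamma,y_\gamma)$.

On $Z_c$, the products of $E(z)$ with the flats of the invariant class form a $\Gamma$-invariant family of parallel flats of dimension at least $k+1$. Their union is closed and convex. Project $b(z)$ to this union, and let $\Delta(z)$ be the ball of radius $T$ about the projection, in the flat of the family through that point. The ball $\Delta_\gamma(z)$ is obtained from $b_\gamma(z)$ in the same way. Projection is $1$-Lipschitz, so \eqref{eq:new} follows from \eqref{eq:lip}.

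On $Z_b$, put $q(z)=\eta(z)$. On $Z_a\cup Z_b$, define
\[
\Delta(z)=\big\{\big(x,\psi^{q(z)}_{T+r}(y)\big):x\in E(z),\ r\in\R,\ d(x,x_0)^2+r^2\le T^2\big\},
\]
provided that $d(y,q(z))\ge2T$. This is a Euclidean ball of radius $T$ and of dimension $\dim E(z)+1$. The ball $\Delta_\gamma(z)$ is given by the same formula with $x_\gamma$, $y_\gamma$ and $q_\gamma(z)$ in place of $x_0$, $y$ and $q(z)$. We compare two such balls by matching the points with the same parameters $x-x_\gamma$ and $r$. On $Z_b$ we have $q_\gamma=q$, so \eqref{eq:new} follows from \eqref{eq:lip} and the first inequality of Lemma \ref{lem:slide}.

On $Z_a$, all the fields $q_\gamma$ are $\Gl$-invariant. So the function
\[
\varphi(z)=\max_{\gamma,\gamma'\in\Sigma}d(q_\gamma(z),q_{\gamma'}(z))
\]
is $\Gl$-invariant. Choose $C$ such that $\nu\{z\in Z_a:\varphi(z)>C\}<1/(2T)$. By Lemma \ref{lem:nuu}, the same bound holds for \emph{every} $\nu_u$. Next choose $R$ so large that
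\[
R':=R-C-\max_{\gamma\in\Sigma}d(o,o_\gamma)>\max\{2T,\,4T^2C\}.
\]
By Step 1, there is $u\in\U(P)$ with $\nu_u(W_R)<1/(2T)$.

Suppose that $z\in Z_a\setminus W_R$ and $\varphi(z)\le C$. Then $d(y_\gamma,q_{\gamma'}(z))\ge R'$ for all $\gamma,\gamma'\in\Sigma$, so the balls $\Delta_\gamma(z)$ are defined. For $0\le r\le2T$, Lemma \ref{lem:slide} gives
\[
d\big(\psi_r^{q_\gamma(z)}(y_\gamma),\psi_r^{q_{\gamma'}(z)}(y_{\gamma'})\big)\le d(y_\gamma,y_{\gamma'})+\frac{4TC}{R'},
\]
and $4TC/R'<1/T$. Together with \eqref{eq:lip}, this gives \eqref{eq:new}. The excluded set has $\nu_u$-measure less than $1/T$. In particular $\B_T^{k+1}$ is non-empty, and we give $\Delta$ a constant value wherever it has not been defined.

\textbf{Step 3.} We return from the limit to the group. The inequalities \eqref{eq:new} are strict, and $H$ acts isometrically on $\B_T^{k+1}$. So Step 2 remains true when $\Delta$ is replaced by a step map that is close enough to it in measure.

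For this step map, let $O$ be the set of $z\in Z$ such that $\alpha(\gamma,z)\in H$ for all $\gamma\in\Sigma$ and \eqref{eq:new} holds. Then $m$-almost every point of $O$ is an interior point of $O$, and hence so is $\nu_u$-almost every point. By the definition of $\nu_u$, there is $j$ with
\[
\mu_{uv_j}(\iota_j^{-1}O)>1-1/T.
\]
Put $D(g)=h_j(g)\Delta(\iota_jg)$. Then $D^\gamma(g)=h_j(g)\Delta_\gamma(\iota_jg)$, so \eqref{eq:sees} holds for every $g\in\iota_j^{-1}O$. Since $uv_j$ is a unitary of $P\vee Q$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
In the setting of Theorem \ref{thmB}, the algebra $P_0$ sees $1$-flats by Lemma \ref{lem:base}. Applying Proposition \ref{prop:step} $k$ times, we find that $P_0\vee\dots\vee P_k$ sees $(k+1)$-flats. Hence $\rk X\ge k+1$.

For Theorem \ref{thmA}, take $B=\mathbb C$. A diffuse algebra contains a sequence of unitaries tending weakly to zero, and such a sequence satisfies condition (i) of Theorem \ref{thmB}.
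\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:prime}]
Let $N\subset L(G)$ be a $\mathrm{II}_1$ subfactor which is not McDuff, and write $N=N_1\bar\otimes\cdots\bar\otimes N_l$ with $\mathrm{II}_1$ factors $N_i$. No $N_i$ is amenable, since otherwise it would be hyperfinite by Connes' theorem and $N$ would be McDuff. Theorem \ref{thmA} gives $l\le\rk X$. In a decomposition with $l$ maximal, every factor is prime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
(i) Let $\Phi$ be a finite group with an irreducible representation of dimension $d$. Then $M_d(L(G))$ is a corner of $L(G\times\Phi)$. The pair $G\times\Phi\le H\times\Phi$ satisfies our standing assumptions, with $\Phi$ acting trivially on $X$.

A non-zero $*$-homomorphism as in the statement restricts to a unital one from $C^*_r(\F_2^{\,n+1})$ into a corner $pL(G\times\Phi)p$. The domain has a unique tracial state, so this map extends to an embedding of $L(\F_2^{\,n+1})$. The corner thus contains $n+1$ commuting copies of $L(\F_2)$. Theorem \ref{thmA} gives $\rk X\ge n+1$, a contradiction.

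(ii) Suppose that there is such an action on $\Omega_0\subset\Omega$. Put $p=1_{\Omega_0}$ and $M=L^\infty(\Omega)\rtimes G$. Since the action is free, it gives a copy of $L(\F_2^{\,n}\times\Z)$ in $pMp$. Let $\phi$ be the transformation that generates $\Z$, and let $v$ be the corresponding unitary. Then $\|(v^j)_g\|_2^2$ is the measure of $\{x\in\Omega_0:\phi^jx=gx\}$. For fixed $g$, these sets are disjoint as $j$ varies, so their measures tend to zero. Theorem \ref{thmB} applies with $P_0=L(\Z)$ and $k=n$, and again gives $\rk X\ge n+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The groups in (i), (ii) and (iii) are exact by \cite{GHW}, \cite{Lec} and \cite{CN}, respectively. In (i), take $X$ to be the symmetric space of $H$, so that $\rk X$ is the real rank. In (ii), take the Davis realization of the building. By \cite{CH}, $\rk X$ is the largest rank of a free abelian subgroup of $W$. In (iii), $\rk X\le\dim X$. In each case the bound follows from Theorem \ref{thmA}.

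For the last assertion, $\SL_n(\R)$ has real rank $n-1$, while $\SL_m(\Z)$ contains a block diagonal copy of $\F_2^{\,n}$ when $m\ge2n$. So Corollary \ref{cor:embed}(i) applies.
\end{proof}

\begin{rmk}\label{rmk:sharp}
If $G$ is exact and contains $\F_2^{\,n}$ with $n=\rk X$, then $n$ is exactly the largest number of pairwise commuting non-amenable subfactors of $L(G)$.

For example, let $G$ be a graph product of finite groups of order at least $3$ over an arbitrary finite graph. It acts geometrically on a right-angled building $X$ \cite[Chapter 18]{Dav}. By \cite{CH,Kra}, $\rk X$ is the largest $n$ such that the graph contains a join of $n$ pairs of non-adjacent vertices. The two vertex groups of each pair generate a free product that contains $\F_2$. So for all these groups, $L(G)$ determines the largest dimension of a flat in the building.
\end{rmk}

\end{document}
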